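# Lipschitz Regularity of Area-Minimizing Surfaces in 3D Spaces with Ricci Curvature Bounded Below

Claude

*Autonomous unpublished manuscript*

## Abstract

In a noncollapsed limit of 3-manifolds with Ricci curvature bounded below, for example any convex hypersurface in $\mathbf R^4$, an area-minimizing or isoperimetric boundary is locally bi-Lipschitz to the plane at every point. It has bounded integral curvature, misses the vertices of the ambient space, and meets the edges orthogonally. In smooth manifolds the estimates depend only on lower bounds for Ricci curvature and volume.

Lipschitz cannot be improved to $C^1$. In a typical convex hypersurface, which is itself $C^1$, every area-minimizing surface has a dense set of points at which every plane is a tangent plane.

# 1. Introduction

Morgan [M2, Thm. 3.1] described area-minimizing surfaces in the boundary of a convex polytope in $\mathbf R^4$: they are surfaces everywhere, they stay away from the vertices, and they are perpendicular to the edges. A polytope has finitely many edges and is flat elsewhere. In a general convex hypersurface the edges and vertices can be dense, and in a limit of manifolds with Ricci curvature bounded below there are no given coordinates at all. We prove that such spaces still have an interior regularity theorem with no exceptional set.

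Our main Theorem 4.1 concerns a surface $\Sigma$ which minimizes area, with or without a volume constraint, in a 3D noncollapsed Ricci limit space $X$. It says that $\Sigma$, with the distance of $X$, is locally bi-Lipschitz to $\mathbf R^2$. More precisely, at every point of $\Sigma$ the tangent cone to $X$ is the product of a line with a flat two-dimensional cone, and $\Sigma$ is locally $(1+\varepsilon)$-bi-Lipschitz to that two-dimensional cone. Intrinsically $\Sigma$ is a surface of bounded integral curvature in the sense of Alexandrov.

Behind this lies Theorem 3.2, an estimate in smooth manifolds. It provides bi-Lipschitz charts of definite size on an area-minimizing surface with no assumption on sectional curvature or injectivity radius.

Theorem 5.1 shows that Lipschitz is the right category. In most convex graphs over $\mathbf R^3$, in the sense of Baire, no open piece of any area-minimizing surface is $C^1$, or even a Lipschitz graph.

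The closest earlier results are due to Mondino and Semola [MS] and, for limits of minimizers, to Ding [D]; see also [FMS]. They hold in all dimensions, and those of [MS] hold in synthetic RCD spaces. By [MS], a minimizing boundary is a bi-Hölder manifold off a closed set of ambient codimension at least three. Mondino and Semola remark [MS, Sect. 1.2] that Lipschitz regularity would first require a better structure theory for the ambient space. Bi-Lipschitz ambient charts at regular points have recently been obtained in [O], but in such a chart a minimizer is only a quasiminimizer, and we make no use of them. For the related free boundary problem, Edelen and Li [EL] prove regularity in locally polyhedral domains, and Leonardi and Vianello [LV] prove that minimizers miss the vertices of 3D convex domains.

Dimension three is essential to the statement, since in dimension four a minimizer can pass through an isolated vertex [M1]. We do not treat prescribed boundary points, or synthetic spaces which are not known to be limits of smooth manifolds.

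**1.1. The proofs.** A penalization, in the spirit of [CL], exhibits every minimizer in $X$ as a limit of smooth, almost stable, almost minimizing surfaces. On these, stability and the Gauss equation make the negative part of the Gauss curvature small in $L^1$, as in [FCS]. A theorem of Bonk and Lang [BL] turns control of total curvature into bi-Lipschitz charts; for surfaces in Euclidean space this idea goes back to Toro [T] and Müller and Šverák [MŠ].

These considerations are intrinsic. They do not prevent the surface from forming thin tubes or from returning close to itself, and stable surfaces can indeed do the latter (Remark 3.2.1). The main step, Lemma 3.6, is that at small scales the intrinsic and ambient distances nearly agree. We blow up at the first scale where they do not. Minimality forces the limit space to split off a line. Below that scale the charts are available, and in them a discrepancy between the two distances would give the surface more area than minimality allows.

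For Theorem 5.1 we insert a network of very shallow edges, which every minimizer must cross, and by Theorem 4.1 must cross orthogonally.

# 2. Preliminaries

**2.1. Limit spaces.** A *limit space* is a pointed Gromov–Hausdorff limit $X$ of complete smooth Riemannian 3-manifolds $(M_i,p_i)$ without boundary, with Ricci curvature uniformly bounded below and with the volumes of the balls $B_1(p_i)$ bounded away from zero. Every complete convex hypersurface in $\mathbf R^4$ is a limit space, by smooth convex approximation.

We write $d$ for distance and $|F|$ for three-dimensional Hausdorff measure. The *density* of $X$ at $p$ is
$$\Theta(p)=\lim_{r\to0}\frac{|B_r(p)|}{4\pi r^3/3}\in(0,1].$$
We use three standard facts.

(a) *Volume convergence* [CC2]. The volume measures of the $M_i$ converge to that of $X$.

(b) *Splitting* ([CC1, Sect. 6], [CCM]). Suppose that the lower Ricci bounds tend to $0$. Suppose that on every ball a function $t:X\to\mathbf R$ is the uniform limit of harmonic functions $b_i$ with $\int(|\nabla b_i|-1)^2\to0$. Then $X$ is isometric to a product $Y\times\mathbf R$, with $t$ as the second coordinate.

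(c) *Differentiation.* If a Lipschitz function $f$ on $X$ is not 1-Lipschitz, then at some point, along some sequence of scales, $X$ blows up to $\mathbf R^3$ and $f$ blows up to a linear function of slope greater than $1$. Indeed, the pointwise Lipschitz constant of $f$ exceeds $1$ on a set of positive measure [AGS]. At almost every point the tangent cones are Euclidean [CC2], and the blowups of $f$ are linear with that constant as slope [Ch, Thm. 10.2].

**2.2. Minimizers.** Let $P(E,B)$ denote the perimeter of a set $E$ in an open set $B$; see [ABS] or [MS]. We call $E$ a *minimizer* in an open set $U\subset X$ if every point of $U$ lies in a ball $B$ in which $E$ has finite perimeter and, for some $\Lambda\ge0$,
$$P(E,B)\le P(F,B)+\Lambda\,\big|\,|F\cap B|-|E\cap B|\,\big|\qquad\text{whenever }E\triangle F\Subset B. \tag{2.1}$$

The case $\Lambda=0$ is area minimization. The definition also includes minimizers of area minus a constant times volume. It includes isoperimetric regions if $X$ is compact, or more generally if unit balls have volume bounded below, because the isoperimetric profile is then locally Lipschitz [APPS].

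By $\partial E$ we mean the set of points all of whose neighborhoods meet both $E$ and its complement in positive measure.

**2.3. Density estimates and compactness.** Suppose that $E$ satisfies (2.1), or the weaker inequality with last term $\Lambda|E\triangle F|$. At small scales $E$ is then a quasiminimizer. By [KKLS], for $x\in\partial E\cap B$ and small $r$, each of $B_r(x)\cap E$ and $B_r(x)\setminus E$ contains, up to a null set, a ball of radius $cr$. The constant $c$ and the range of $r$ depend only on $\Lambda$, the Ricci and volume bounds, and the distance to $\partial B$. In particular $|\partial E\cap B|=0$, and for such sets $L^1$ convergence implies local Hausdorff convergence of the boundaries.

Along a convergent noncollapsing sequence of manifolds or limit spaces with a common lower Ricci bound, the following hold after passing to a subsequence ([ABS, Sect. 3], [MS, Sect. 2]).

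(a) Uniformly bounded sets of uniformly bounded perimeter converge in $L^1$, and perimeter is lower semicontinuous.

(b) A bounded set of finite perimeter in the limit is the $L^1$ limit of uniformly bounded sets whose perimeters converge to its perimeter.

(c) Sets satisfying (2.1) in convergent balls, with fixed $\Lambda$, converge locally in $L^1$ to a set satisfying (2.1) in the limit ball. (The volume term is continuous in $L^1$ and does not affect the usual comparison.)

**2.4. Intrinsic geometry of surfaces.** Let $K=K^+-K^-$ denote Gauss curvature and $D_s=D_s(x)$ an intrinsic ball. Let $\mathbb D_r$ be the closed Euclidean disc of radius $r$, and $C_\theta$ the flat cone of total angle $\theta$.

(a) *The Fiala–Hartman inequality* ([Ha], [SST, Chapt. 4]). Suppose that $\overline D_1$ is compact in a smooth surface. For almost every $s<1$, $\overline D_s$ is a surface with piecewise smooth or empty boundary, and
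$$\operatorname{area}D_1\le\int_0^1(1-s)\,G(s)\,ds,\qquad G(s)=2\pi\chi(\overline D_s)-\int_{D_s}K.$$

(b) *The Bonk–Lang theorem* [BL]. A complete Riemannian plane with $\int K^+<2\pi$ and $\int K^-<\infty$ is $L$-bi-Lipschitz to $\mathbf R^2$, where
$$L^2=\frac{2\pi+\int K^-}{2\pi-\int K^+}.$$

(c) *Bounded integral curvature* ([AZ], [Re]). A length metric on a topological surface has bounded integral curvature if it is locally a uniform limit of the distances of Riemannian surfaces with $\int|K|$ bounded. It then has a locally finite curvature measure, whose atom at a point of total angle $\theta$ is $2\pi-\theta$. By a theorem of Burago ([Bu]; see [Re, Thm. 9.10]), if $\theta>0$ then for every $\varepsilon>0$ some neighborhood of the point is $(1+\varepsilon)$-bi-Lipschitz to a neighborhood of the vertex in $C_\theta$, with the point going to the vertex. If $\theta=0$, balls about the point have area $o(r^2)$.

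**2.5. Logarithmic cutoffs.** Let $r_2\ge2r_1$. The *logarithmic cutoff* $\eta$ from $r_1$ to $r_2$ about $p$ equals $1$ on $B_{r_1}(p)$, equals $0$ outside $B_{r_2}(p)$, and is an affine function of $\log d(p,\cdot)$ in between. If a measure $m$ satisfies $m(B_r(p))\le Ar^2$ for $r_1\le r\le r_2$, then integration by parts gives
$$\int|\nabla\eta|^2\,dm\le\frac{4A}{\log(r_2/r_1)}.$$

# 3. Uniform Regularity in Smooth 3D Manifolds

Theorem 3.2 gives estimates in smooth manifolds which survive passage to a limit space. Fix $v>0$. Unless otherwise stated, the positive constants $c$ and $C$ in this section depend only on $v$.

**3.1. Admissible surfaces.** Let $M$ be a complete smooth 3-manifold. Let $E\subset M$ be an open set whose boundary in $B=B_R(p)$ is a smooth properly embedded surface $\Sigma$, with $E$ on one side. Denote its unit normal by $n$ and its second fundamental form by $A$. We call $\Sigma$ *$\delta$-admissible in $B$* if
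$$\operatorname{Ric}\ge-\delta^2,\qquad |B_r(x)|\ge vr^3\quad\text{for }x\in B,\ r\le R,$$
$$P(E,B)\le P(F,B)+\delta|E\triangle F|\qquad\text{whenever }E\triangle F\Subset B, \tag{3.1}$$
and, for every compactly supported Lipschitz function $f$ on $\Sigma$,
$$\int_\Sigma\big(|A|^2+\operatorname{Ric}(n,n)\big)f^2\le\int_\Sigma|\nabla f|^2+\delta^2f^2. \tag{3.2}$$

An area-minimizing boundary satisfies (3.1) and (3.2) with $\delta=0$. By (3.1) the mean curvature satisfies $|H|\le\delta$. Admissibility passes to smaller balls, and multiplying lengths by $k$ replaces $(\delta,R)$ by $(\delta/k,kR)$.

We write $d_\Sigma$ for intrinsic distance, which is infinite between different components, and $\rho$ for signed distance from $\partial E$, negative in $E$.

**3.2. Theorem (Uniform bi-Lipschitz charts).** *There are constants $L=L(v)$ and $\tau=\tau(v,\varepsilon)>0$ with the following property. Let $\Sigma$ be $\delta$-admissible in $B_R(p)$, with $\delta R\le1$ and $p\in\Sigma$.*

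*(a) There is an $L$-bi-Lipschitz embedding $\varphi:\mathbb D_{R/L}\to(\Sigma,d)$ with $\varphi(0)=p$. Its image contains $\Sigma\cap B_{R/L^2}(p)$, and on its image $\int|K|\le2\pi$.*

*(b) If $x,y\in\Sigma$, $x\in B_{R/4}(p)$, and $d(x,y)\le\tau R$, then*
$$d_\Sigma(x,y)\le(1+\varepsilon)\,d(x,y).$$

*3.2.1. Remark.* Stability cannot replace (3.1). In the cone $\mathbf R^2/\{\pm1\}$, take the geodesic $y=s$ for small $s>0$, and round off the vertex away from it. Its product with $\mathbf R$ is an embedded stable minimal surface in a manifold of nonnegative curvature, with two sheets only $2s$ apart. The volume bound is also needed, as the cylinder $S^1\times\mathbf R\times\{0\}$ in a thin $S^1\times\mathbf R^2$ shows.

**3.3. Lemma (Area and curvature).** *Let $\Sigma$ be as in Theorem 3.2. For $0<T\le r\le R/8$,*
$$cr^2\le\operatorname{area}(\Sigma\cap B_r(p))\le Cr^2,\qquad \big|\{|\rho|<T\}\cap B_r(p)\big|\le CTr^2. \tag{3.3}$$
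*These bounds do not require (3.2). For $r\le R/64$,*
$$\int_{\Sigma\cap B_r(p)}K^-\le\frac{C}{\log(R/r)}. \tag{3.4}$$

*Proof.* Comparison of $E$ with $E\setminus B_r(p)$ and Bishop's inequality give the upper area bound, for all $r\le R/2$.

Along a shortest geodesic leaving $\Sigma$, the Riccati inequality gives
$$\Delta|\rho|\le\delta+\delta^2|\rho|. \tag{3.5}$$
As usual, this holds in the sense of distributions across the cut locus, on $B_{R/2}(p)\setminus\Sigma$. It also bounds the Jacobian of the normal exponential map by $C$ up to the cut locus. A point of $B_r(p)$ has its nearest point of $\partial E$ in $B_{2r}(p)$, so
$$\big|\{|\rho|<T\}\cap B_r(p)\big|\le CT\operatorname{area}(\Sigma\cap B_{2r}(p)).$$
This proves the bound on the tube. For $T=r$ the left side is $|B_r(p)|\ge vr^3$, which proves the lower area bound.

Let $e_1,e_2$ be an orthonormal tangent frame. In dimension three the Gauss equation reads
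$$2K=\operatorname{Ric}(e_1,e_1)+\operatorname{Ric}(e_2,e_2)-\operatorname{Ric}(n,n)+H^2-|A|^2.$$
Hence $2K^-\le|A|^2+\operatorname{Ric}(n,n)+2\delta^2$, the right side being nonnegative. By (3.2),
$$2\int K^-f^2\le\int|\nabla f|^2+3\delta^2f^2.$$
Take for $f$ the logarithmic cutoff from $r$ to $\sqrt{rR}$. The right side is at most $C/\log(R/r)+Cr/R$, which proves (3.4). ∎

By an *expanding sequence* we mean surfaces $\Sigma_i\subset M_i$ which are $\delta_i$-admissible in $B_{R_i}(p_i)$, with $p_i\in\Sigma_i$, $\delta_iR_i\le1$, and $R_i\to\infty$. The next lemma is a version for limits of the splitting theorem of Anderson and Rodríguez [AR].

**3.4. Lemma (Splitting).** *For an expanding sequence, after passing to a subsequence, $(M_i,p_i)$ converges to a product $Y\times\mathbf R$ and $\rho_i$ converges to the second coordinate $t$. In particular $\Sigma_i$ converges to $Y\times\{0\}$.*

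*If the limit is $\mathbf R^3$, then every weak limit of the area measures of the $\Sigma_i$ is at most Lebesgue measure on the plane $\{t=0\}$.*

*Proof.* By compactness we may assume that the manifolds and the 1-Lipschitz functions $\rho_i$ converge. We take $i$ large and often omit it.

Fix $T>0$ and a Lipschitz function $0\le\eta\le1$ supported in a ball of fixed radius about $p$. On $\{\rho>0\}$ put
$$w=(\eta-\rho/T)^+.$$
For $0<s<1$, compare $E$ with $\overline E\cup\{w>s\}$. This removes $\Sigma\cap\{\eta>s\}$ from the boundary and adds at most $\{w=s\}$. Integrating (3.1) in $s$ by the coarea formula, we get
$$\int_\Sigma\eta\le\int_{\{\rho>0\}}|\nabla w|+\delta w. \tag{3.6}$$

Put $\delta'=\delta+2\delta^2T$. By (3.5), $\mu=\delta'-\Delta\rho$ is a nonnegative measure on $\{0<\rho<2T\}$ near the support of $\eta$. Since $\rho$ is smooth near $\Sigma$, integration by parts and (3.6) give
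$$\int w\,d\mu=\int_\Sigma\eta+\int_{\{\rho>0\}}\nabla w\cdot\nabla\rho+\delta'w
\le\int_{\{\rho>0\}}|\nabla w|+\nabla w\cdot\nabla\rho+(\delta+\delta')w.$$
Almost everywhere on $\{w>0\}$ we have $|\nabla\rho|=1$ and $|\nabla w|\le\frac T2|\nabla w|^2+\frac1{2T}$, and therefore
$$|\nabla w|+\nabla w\cdot\nabla\rho\le\frac T2\Big|\nabla w+\frac{\nabla\rho}T\Big|^2=\frac T2|\nabla\eta|^2.$$

Now let $\eta$ be the logarithmic cutoff from $T$ to $NT$. Then $w\ge1/2$ on $B_{T/2}(p)\cap\{\rho>0\}$. By the tube bound in (3.3) and by 2.5,
$$\limsup_{i\to\infty}\ \mu_i\big(B_{T/2}(p_i)\cap\{\rho_i>0\}\big)\le\frac{CT^2}{\log N}.$$
Let $N\to\infty$, and argue in the same way on the other side of $\Sigma$. Since $\Delta\rho_i$ has no mass on $\Sigma_i$ and $T$ is arbitrary, the total variation of $\Delta\rho_i$ tends to zero on every ball of fixed radius.

Let $b_i$ be the harmonic function on $B_T(p_i)$ with the boundary values of $\rho_i$. Then $|b_i-\rho_i|\le2T$, and
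$$\int|\nabla(\rho_i-b_i)|^2=\int\nabla(\rho_i-b_i)\cdot\nabla\rho_i\le2T\,|\Delta\rho_i|(B_T(p_i))\to0.$$
By the Poincaré inequality and the gradient estimate for harmonic functions, $b_i-\rho_i\to0$ uniformly on $B_{T/2}(p_i)$. Now 2.1(b) gives the splitting. Since $|\rho_i|$ is the distance to $\Sigma_i$, the surfaces converge to $\{t=0\}$.

Suppose finally that the limit is $\mathbf R^3$. Given a compactly supported Lipschitz function $0\le\eta\le1$ there, choose such functions $\eta_i\to\eta$ on $M_i$ with a common Lipschitz constant $\lambda$. By (3.6) and volume convergence,
$$\limsup_{i\to\infty}\int_{\Sigma_i}\eta_i\le\Big(\frac1T+\lambda\Big)\big|\{0\le t\le T\eta\}\big|.$$
As $T\to0$ the right side tends to $\int_{\{t=0\}}\eta$. ∎

The next lemma is purely intrinsic.

**3.5. Lemma (Intrinsic charts).** *Given $a,b>0$ there is $L_1=L_1(a,b)$ with the following property. Let $S$ be a smooth Riemannian surface and $x\in S$. Suppose that $\overline D_1(x)$ is compact and that*
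$$ar^2\le\operatorname{area}D_r(x)\le br^2\quad(0<r\le1),\qquad\int_{D_1(x)}K^-\le\frac a2.$$
*Then there is an $L_1$-bi-Lipschitz embedding $\varphi:\mathbb D_{1/L_1}\to S$ with $\varphi(0)=x$, on whose image $\int|K|\le2\pi$. For $r\le1/L_1$, $\varphi(\mathbb D_r)$ contains $D_{r/L_1}(x)$.*

*Proof.* Here constants depend on $a$ and $b$. Letting $r\to0$ shows that $a\le\pi$.

*Part I: a disc with positive curvature less than $2\pi$.* Consider the function $G$ of 2.4(a). If $\overline D_s$ has no boundary, $G(s)=0$ by Gauss–Bonnet. Otherwise $\chi\le1$, and so in either case $G\le2\pi+a/2<8$. If $G<a$ almost everywhere on $(a/16,1)$, then 2.4(a) gives $\operatorname{area}D_1<a/2+a/2$, a contradiction.

So $G(s)\ge a$ for some $s\ge a/16$ as in 2.4(a). For this $s$ the boundary is nonempty and $2\pi\chi\ge a+\int_{D_s} K\ge a/2$. Hence $\overline D_s$ is a disc, and
$$\int_{D_s}K^+\le2\pi-\frac a2,\qquad\int_{D_s}|K|\le2\pi. \tag{3.7}$$

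*Part II: comparison with a complete plane.* Uniformize the interior of this disc, so that the metric is $g=e^{2u}|dz|^2$ on $\{|z|<1\}$, with $x$ at the origin.

There is $\sigma=\sigma(a,b)>0$ such that
$$D_\sigma\subset\{|z|<1/4\}. \tag{3.8}$$
Indeed, the intrinsic logarithmic cutoff from $\sigma$ to $a/32$ has Dirichlet energy at most $4b/\log(a/(32\sigma))$. If (3.8) fails, this function equals $1$ on a continuum joining $0$ to $\{|z|=1/4\}$. The capacity of such a continuum in the unit disc is bounded below by an absolute constant, and energy is conformally invariant. So (3.8) holds for small $\sigma$.

Choose a smooth function $0\le\zeta\le1$ with compact support in the unit disc, equal to $1$ for $|z|\le3/4$. Let $\omega$ be the measure $\zeta K\,d\!\operatorname{area}$, and put
$$u_0(z)=-\frac1{2\pi}\int\log|z-z'|\,d\omega(z'),\qquad g_0=e^{2u_0}|dz|^2.$$
The smooth metric $g_0$ on $\mathbf C$ has curvature measure $\omega$. It is complete, because $e^{u_0}$ is asymptotic to $|z|^{-\omega(\mathbf C)/2\pi}$ and $\omega(\mathbf C)<2\pi$. By (3.7) and 2.4(b), there is a $C$-bi-Lipschitz homeomorphism $\varphi:\mathbf R^2\to(\mathbf C,g_0)$ with $\varphi(0)=0$.

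The function $h=u-u_0$ is harmonic for $|z|<3/4$. We claim that $|h|\le C$ for $|z|\le1/2$. On a disc of radius $1/8$ in $\{|z|<3/4\}$, the mean of $|u_0|$ is at most $C$. So is the mean of $u$, by Jensen's inequality and $\int e^{2u}\le b$. Hence $h\le C$ for $|z|\le5/8$.

For the lower bound, let $\alpha=\omega^+(\mathbf C)/2\pi\le1-a/4\pi$. In the unit disc, Jensen's inequality bounds $e^{u_0(z)}$ by $C$ times the $\omega^+$-average of $|z-z'|^{-\alpha}$, or simply by $C$ if $\alpha=0$. Thus $\int_0^{1/4}e^{u_0(r)}dr\le C$. On the other hand $\int_0^{1/4}e^{u(r)}dr\ge\sigma$ by (3.8). So $h\ge-C$ somewhere on $[0,1/4]$, and Harnack's inequality proves the claim.

Thus $g$ and $g_0$ are uniformly comparable for $|z|\le1/2$. By (3.8), in both metrics the origin is at distance at least $c$ from $\{|z|=1/4\}$. If $L_1$ is large, shortest paths in either metric between points of $\varphi(\mathbb D_{1/L_1})$ therefore stay in $\{|z|<1/4\}$, and $\varphi$ is the desired embedding.

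A path from $x$ can leave $\varphi(\mathbb D_r)$ only through $\varphi(\partial\mathbb D_r)$. This gives the last assertion. ∎

Lemma 3.3 bounds below the area of ambient balls, while Lemma 3.5 requires this for intrinsic balls. The following lemma closes the gap.

**3.6. Lemma (Intrinsic and ambient distance).** *Assertion (b) of Theorem 3.2 holds.*

*Proof.* We may assume $R=1$ and $\varepsilon\le1$. Call a pair of distinct points of $\Sigma$ *bad* if $d_\Sigma(x,y)\ge(1+\varepsilon)d(x,y)$, and put
$$\beta(x)=\inf\{d(x,y):(x,y)\text{ is bad}\}.$$
Since $\Sigma$ is smooth and properly embedded, $\beta$ has a positive lower bound on compact subsets of $\Sigma$. If the lemma fails, there are surfaces $\Sigma_i$ and points of $\Sigma_i\cap B_{1/4}(p_i)$ at which $\beta\le\tau_i\to0$.

*Part I: the first bad scale.* Put $N_i=\tau_i^{-1/2}$ and start at such a point. Whenever there is a point $x'\in\Sigma_i$ within distance $N_i\beta(x)$ of the current point $x$ with $\beta(x')<\beta(x)/2$, move to $x'$. The total displacement is at most $2\tau_i^{1/2}$, so the process ends, at some point $x_i$.

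Rescale so that $\beta(x_i)=1$. We obtain an expanding sequence based at $x_i$. It has a bad pair $(x_i,y_i)$ with $1\le d(x_i,y_i)\le2$, and
$$d_{\Sigma_i}(z,z')\le2d(z,z')\qquad\text{for }z,z'\in\Sigma_i\cap B_{N_i}(x_i)\text{ with }d(z,z')<1/2. \tag{3.9}$$

By Lemma 3.4 we may assume that $M_i\to Y\times\mathbf R$, $\Sigma_i\to Y$, $x_i\to x$, and $y_i\to y\ne x$. The factor $Y$ is a geodesic space. Suppose that points $z_i,z_i'\in\Sigma_i$ converge to $z,z'$. Subdivide a geodesic from $z$ to $z'$ into steps shorter than $1/4$, approximate the division points in $\Sigma_i$, and apply (3.9). This gives
$$\limsup d_{\Sigma_i}(z_i,z_i')\le2d(z,z').$$
Hence a subsequence of the functions $f_i=d_{\Sigma_i}(x_i,\cdot)$ converges locally uniformly to a 2-Lipschitz function $f$ on $Y$. Since $f(x)=0$ and $f(y)\ge(1+\varepsilon)d(x,y)$, it is not 1-Lipschitz.

*Part II: a second blowup.* Extend $f$ to $Y\times\mathbf R$ independently of $t$ and apply 2.1(c). By translation in $t$, the point provided there may be taken on $Y\times\{0\}$. Recenter, rescale, subtract constants from the $f_i$, and take a diagonal sequence. We obtain a new expanding sequence with the following properties:

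- $M_j\to\mathbf R^3$, with orthonormal coordinates $(\xi_1,\xi_2,t)$, and $\rho_j\to t$;
- the functions $f_j$ on $\Sigma_j$ are 1-Lipschitz for $d_{\Sigma_j}$ and converge locally uniformly to $\alpha\xi_1$, where $\alpha>1$;
- by (3.9), $d_{\Sigma_j}\le2d$ on balls about the base point with radii tending to infinity.

Using distances from faraway points, choose also 1-Lipschitz functions $h_j$ on $M_j$ which converge locally uniformly to $\xi_2$.

*Part III: too much area.* About the base point, for $r\le1$,
$$\Sigma_j\cap B_{r/2}\subset D_r\subset\Sigma_j\cap B_r.$$
So by (3.3) and (3.4), Lemma 3.5 applies for large $j$ with fixed $a$ and $b$. It provides embeddings $\varphi_j:\mathbb D\to\Sigma_j$ of a fixed disc which are uniformly bi-Lipschitz for $d_{\Sigma_j}$, and hence for $d$. A subsequence converges to a bi-Lipschitz embedding $\varphi$ of $\mathbb D$ in the plane $\{t=0\}$. Let $m>0$ be the area of its image. By Lemma 3.4,
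$$\limsup\operatorname{area}\varphi_j(\mathbb D)\le m. \tag{3.10}$$

The map $F_j=(f_j,h_j)$ from $\varphi_j(\mathbb D)$ to $\mathbf R^2$ has Jacobian at most $|\nabla f_j||\nabla h_j|\le1$, so it does not increase area. The maps $F_j\circ\varphi_j$ converge uniformly to $(\alpha\xi_1,\xi_2)\circ\varphi$, a bi-Lipschitz embedding whose image has area $\alpha m$. By degree theory, the images of the $F_j\circ\varphi_j$ eventually contain any given compact subset of the interior of that image. Therefore
$$\liminf\operatorname{area}\varphi_j(\mathbb D)\ge\alpha m,$$
which contradicts (3.10). ∎

*Proof of Theorem 3.2.* It remains to prove (a). By Lemma 3.6 with $\varepsilon=1$, we have $d_\Sigma\le2d$ on $\Sigma\cap B_{cR}(p)$. By (3.3), the intrinsic balls about $p$ of radius $r\le cR$ then have area between $ar^2$ and $br^2$, where $a$ and $b$ depend only on $v$. By (3.4), after decreasing $c$, we have $\int_{D_{cR}(p)}K^-\le a/2$.

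Apply Lemma 3.5 at scale $cR$. The resulting chart is $2L_1$-bi-Lipschitz for $d$. For $L\ge2L_1$ large, its restriction to $\mathbb D_{R/L}$ covers $D_{R/(LL_1)}(p)$, which contains $\Sigma\cap B_{R/L^2}(p)$. ∎

# 4. Regularity in 3D Limit Spaces

Our main Theorem 4.1 applies to every minimizer in a limit space, whether or not it is a limit of minimizers.

**4.1. Theorem (Regularity in limit spaces).** *Let $X$ be a 3D noncollapsed Ricci limit space. Let $E$ be a minimizer in an open set $U$, in the sense of 2.2, and let $\Sigma=\partial E\cap U$. For $p\in\Sigma$ put $\theta=2\pi\Theta(p)$.*

*(a) With the distance of $X$, $\Sigma$ is everywhere locally bi-Lipschitz to $\mathbf R^2$. For every $\varepsilon>0$, some neighborhood of $p$ in $\Sigma$ is $(1+\varepsilon)$-bi-Lipschitz to a neighborhood of the vertex in $C_\theta$.*

*(b) The induced length metric on $\Sigma$ has bounded integral curvature, with total angle $\theta$ at $p$.*

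*(c) Every tangent cone to $X$ at $p$ is $C_\theta\times\mathbf R$. Every blowup of the signed distance from $\Sigma$ is the $\mathbf R$ coordinate of such a splitting. In particular $E$ blows up to $C_\theta\times(-\infty,0)$.*

*4.1.1. Remarks.* Call $p$ a vertex of $X$ if some tangent cone at $p$ contains no line, and an edge point if the tangent cone is $C_\theta\times\mathbf R$ with $\theta<2\pi$. Then (c) says that $\Sigma$ contains no vertex and is orthogonal to the edge at every edge point. By (b), $\Sigma$ contains only countably many singular points of $X$, and the sum of $1-\Theta$ over them is locally finite.

In a convex hypersurface, an area-minimizing flat chain modulo two is locally the boundary of a region, away from its own boundary. So the theorem covers unoriented surfaces there as well.

**4.2. Lemma (Approximation).** *Let $M_i\to X$, and let $E$ and $p$ be as in Theorem 4.1. There are $v,\delta,R>0$ with $\delta R\le1$ and, along a subsequence, sets $E_i\subset M_i$ and points $q_i\in\partial E_i$ tending to $p$, such that $\partial E_i$ is $\delta$-admissible in $B_R(q_i)$. Near $p$, $E_i\to E$ in $L^1$ and $\partial E_i\to\Sigma$ in the Hausdorff sense.*

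*Proof.* Choose $r$ so that (2.1) holds in $B_{4r}(p)$. Intersecting $E$ with a suitable ball of radius between $3r$ and $4r$, we may assume that $E$ is bounded, has finite perimeter in $X$, and satisfies (2.1) in $B_{3r}(p)$.

Let $h$ be the signed distance from $\partial E$. It is 1-Lipschitz. By 2.3, almost everywhere in $B_{3r}(p)$ it is negative on $E$ and positive off $E$. Choose points $p_i\to p$ and smooth functions $h_i\to h$ on $M_i$ with $|\nabla h_i|\le2$. By 2.3(b), choose uniformly bounded sets $G_i\to E$ with $P(G_i)\to P(E)$.

Let $E_i$ minimize
$$P(F)+\int_Fh_i+\Lambda\,\big|\,|F|-|G_i|\,\big|$$
among sets $F$ which agree with $G_i$ outside $B_r(p_i)$. Compare with $G_i$ and use 2.3(a). A subsequence of the $E_i$ converges to a set $E'$ which agrees with $E$ outside $\overline B_r(p)$ and satisfies
$$P(E')+\int_{E'}h+\Lambda\,\big|\,|E'|-|E|\,\big|\le P(E)+\int_Eh.$$
By (2.1),
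$$\int_{E\triangle E'}|h|=\int_{E'}h-\int_Eh\le0.$$
Thus $E'=E$.

In $B_r(p_i)$ the sets $E_i$ satisfy (3.1) with a constant independent of $i$. By 2.3 their boundaries $\Sigma_i$ in these balls converge to $\Sigma$, and we may choose $q_i\in\Sigma_i$ tending to $p$. The volume bound in 3.1 follows from the Bishop–Gromov inequality.

It remains to check smoothness and (3.2). Among competitors of its own volume, $E_i$ minimizes $P(F)+\int_Fh_i$. By the standard regularity theory in smooth 3-manifolds (see [M3]), $\Sigma_i$ is a smooth surface on which $H+h_i$ is constant. The second variation gives
$$\int_{\Sigma_i}\big(|A|^2+\operatorname{Ric}(n,n)\big)f^2\le\int_{\Sigma_i}|\nabla f|^2+2f^2\qquad\text{if }\int_{\Sigma_i}f=0, \tag{4.1}$$
for compactly supported $f$.

Fix a small radius $r_1$. By the two area bounds in (3.3), there is $R\ll r_1$ such that the area of $\Sigma_i$ in $B_{r_1}(q_i)\setminus B_{2R}(q_i)$ is bounded below independently of $i$. Let $0\le\zeta_i\le1$ be uniformly Lipschitz functions equal to $1$ on this annulus, and to $0$ on $B_R(q_i)$ and outside $B_{2r_1}(q_i)$.

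Given $f$ supported in $\Sigma_i\cap B_R(q_i)$, apply (4.1) to $f-\lambda\zeta_i$, where $\lambda=\int f/\int\zeta_i$. The two terms have disjoint supports, and $|A|^2+\operatorname{Ric}(n,n)$ is bounded below. Hence
$$\int\big(|A|^2+\operatorname{Ric}(n,n)\big)f^2\le\int\big(|\nabla f|^2+2f^2\big)+C\lambda^2.$$
By the Cauchy–Schwarz inequality, $\lambda^2\le C\int f^2$. The constants are independent of $i$, so (3.2) holds for some fixed $\delta$. Finally decrease $R$ so that $\delta R\le1$. ∎

*Proof of Theorem 4.1. Part I: charts.* Apply Theorem 3.2 to the surfaces $\Sigma_i$ of Lemma 4.2. A subsequence of the charts $\varphi_i$ converges to an $L$-bi-Lipschitz embedding $\varphi:\mathbb D_{R/L}\to\Sigma$. A point of $\Sigma\cap B_{R/L^2}(p)$ is a limit of points in the images of the $\varphi_i$, and so lies in the image of $\varphi$. This proves the first assertion of (a).

*Part II: the length metric.* Let $x_i,y_i\in\Sigma_i$ converge to points $x,y$ near $p$. We claim that
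$$d_{\Sigma_i}(x_i,y_i)\to d_\Sigma(x,y). \tag{4.2}$$
Because of the charts, shortest paths between such points are short and stay well inside $B_{R/4}$. Shortest paths in $\Sigma_i$ subconverge to a path in $\Sigma$, so $d_\Sigma(x,y)\le\liminf d_{\Sigma_i}(x_i,y_i)$. Conversely, divide a shortest path in $\Sigma$ into steps shorter than $\tau(v,\varepsilon)R/2$, approximate the division points in $\Sigma_i$, and apply Theorem 3.2(b). This gives $\limsup d_{\Sigma_i}(x_i,y_i)\le(1+\varepsilon)d_\Sigma(x,y)$ for every $\varepsilon$, which proves (4.2).

In the charts the distances are uniformly Lipschitz, so (4.2) is uniform near the origin. Since $\int|K|\le2\pi$ on the image of each $\varphi_i$, the metric $d_\Sigma$ has bounded integral curvature. Its total angle $\theta'$ at $p$ is positive, because it is bi-Lipschitz to the Euclidean metric. By Burago's theorem 2.4(c), small neighborhoods of $p$ in $(\Sigma,d_\Sigma)$ are $(1+\varepsilon)$-bi-Lipschitz to neighborhoods of the vertex in $C_{\theta'}$.

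By (4.2) and Theorem 3.2(b), $d_\Sigma(x,y)/d(x,y)\to1$ as $x,y\to p$. So the same conclusion holds for $(\Sigma,d)$.

*Part III: tangent cones.* Consider scales $s_j\to0$ along which $(X,d/s_j,p)$ and the rescaled signed distance from $\Sigma$ converge. Near $p$ the signed distances from $\Sigma_i$ converge uniformly to the signed distance from $\Sigma$. So if $i(j)$ grows fast enough, the surfaces $\Sigma_{i(j)}\subset M_{i(j)}$, rescaled by $1/s_j$, form an expanding sequence with the same limits.

By Lemma 3.4 the tangent cone is $Y\times\mathbf R$ and the limit function is the second coordinate. The factor $Y$ is the blowup of $(\Sigma,d)$, which is $C_{\theta'}$ by Part II. The volume ratio of $C_{\theta'}\times\mathbf R$ on its axis is $\theta'/2\pi$, and by volume convergence this equals $\Theta(p)$. Hence $\theta'=\theta$, and all assertions follow. ∎

# 5. Typical Convex Hypersurfaces

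Theorem 5.1 shows that a minimizer need not be $C^1$ anywhere, even when the ambient space is a $C^1$ convex hypersurface.

Let $\mathcal C$ be the set of convex 1-Lipschitz functions $u:\mathbf R^3\to\mathbf R$ with $u(0)=0$. Under locally uniform convergence it is a compact metrizable space. Let $X_u$ be the graph of $u$ with its intrinsic distance $d_u$, identified with $\mathbf R^3$ by projection. Then
$$|x-y|\le d_u(x,y)\le\sqrt2\,|x-y|.$$
If $u_j\to u$, then $d_{u_j}\to d_u$ locally uniformly (see [BBI, Sect. 10.2]), and the volume densities converge almost everywhere. Thus 2.3 applies, with uniform constants and with the usual $L^1$ convergence in $\mathbf R^3$.

Call a plane through the origin a *tangent plane* to $\Sigma$ at $x$ if it is the local Hausdorff limit of $(\Sigma-x)/s_j$ for some sequence $s_j\to0$.

**5.1. Theorem (Minimizers are typically nowhere $C^1$).** *For a residual set of $u\in\mathcal C$, the hypersurface $X_u$ is $C^1$ and has the following property. For every minimizer $E$ in an open set $U\subset X_u$, there is a residual set of points of $\Sigma=\partial E\cap U$ at which every plane is a tangent plane. In particular, no nonempty open subset of $\Sigma$ is a $C^1$ surface or a Lipschitz graph.*

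*5.1.1. Remark.* By Theorem 4.1 and Rademacher's theorem, the same surface has a unique tangent plane at almost every point.

We need one definition. Let $e$ be a unit vector and $k$ a positive integer. A point $x\in\partial E$ is *$(e,k)$-flat in* an open set $V$ if for some $s<1/k$ the closed Euclidean ball of radius $s$ about $x$ lies in $V$, and $(E-x)/s$ differs in the unit ball from one of the two halfspaces bounded by $e^\perp$ by volume less than $1/k$.

**5.2. Lemma.** *Fix $e$, $k$, $\Lambda$, and an open Euclidean ball $W$ with center $z$ and radius $r$. Let $\mathcal G$ be the set of $u\in\mathcal C$ with this property: whenever $E$ satisfies (2.1) in $B_{5r}(z)\subset X_u$ and $\partial E$ meets $\overline W$, some point of $\partial E$ is $(e,k)$-flat in the doubled ball $2W$. Then $\mathcal G$ is open and dense.*

*Proof. Part I: $\mathcal G$ is open.* Let $u_j\to u$, and suppose that sets $E_j$ show that $u_j\notin\mathcal G$. By 2.3 a subsequence converges to a set $E$ which satisfies (2.1) in $B_{5r}(z)\subset X_u$, and $\partial E$ meets $\overline W$. If $x\in\partial E$ were $(e,k)$-flat in $2W$, then for large $j$ so would be points of $\partial E_j$ near $x$, with the same radius $s$. Hence $u\notin\mathcal G$.

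*Part II: a network of edges.* Smooth functions with Lipschitz constant less than $1$ are dense in $\mathcal C$. Let $u_0$ be one of them. Its graph has metric $g=I+\nabla u_0\otimes\nabla u_0$. The Euclidean unit vectorfield
$$\xi=g^{-1}e/|g^{-1}e|$$
is $g$-orthogonal to $e^\perp$. Fix a small $\gamma>0$.

By 2.3 there is $\sigma>0$ such that, for all $u\in\mathcal C$ and all $E$ as in the statement, both $E$ and its complement contain, up to a null set, a Euclidean ball of radius $\sigma$ in $2W$. Choose a finite subset of $2W$ which meets every such ball.

Join its points to one another by polygonal paths in $2W$ whose segments, at each of their points $x$, have direction within $\gamma$ of $\pm\xi(x)$. This is possible: near each point three independent directions are allowed, so the classes of points which can be joined in this way are open, and $2W$ is connected.

Let $\ell_1,\dots,\ell_N$ be the distinct lines containing the segments, and put
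$$u=u_0+\beta\sum_{m=1}^N\big(\operatorname{dist}(\cdot,\ell_m)-\operatorname{dist}(0,\ell_m)\big).$$
For small $\beta>0$ this function lies in $\mathcal C$ and is close to $u_0$. We show that $u\in\mathcal G$.

*Part III: the minimizer crosses an edge orthogonally.* Let $E\subset X_u$ be as in the statement. One of the paths joins the interior of $E$ to its exterior, and so contains a point $x\in\partial E$. The tangent cone to $X_u$ at $x$ is the graph of the directional derivative
$$\psi(y)=a\cdot y+\beta\sum_{\ell_m\ni x}\operatorname{dist}(y,\ell_m-x),\qquad|a-\nabla u_0(x)|\le N\beta.$$

If only one line passes through $x$, with unit direction $\xi'$, then the graph of $\psi$ is invariant under translation by $(\xi',a\cdot\xi')\in\mathbf R^4$. Its orthogonal cross-section bounds a convex cone containing no line, and so has total angle less than $2\pi$.

If two or more lines passed through $x$, the same observation would show that the graph of $\psi$ is singular along at least four rays from the origin. This is impossible by Theorem 4.1(c), since the singular set of $C_\theta\times\mathbf R$ is at most a line.

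So there is exactly one line, and we may take $|\xi'-\xi(x)|\le\gamma$. A cone $C_\theta\times\mathbf R$ with $\theta<2\pi$ splits off a line in only one way. By Theorem 4.1(c), $E$ therefore blows up at $x$, along some sequence, to one of the two sets
$$\big\{y:\ \pm\big(y\cdot\xi'+\psi(y)\,a\cdot\xi'\big)<0\big\}.$$
The expression in parentheses differs by at most $C(\gamma+N\beta)|y|$, with $C$ absolute, from
$$y\cdot g(x)\xi(x)=\frac{y\cdot e}{|g(x)^{-1}e|},$$
and $|g^{-1}e|\le1$. If we choose first $\gamma$ and then $\beta$ small enough, $x$ is $(e,k)$-flat in $2W$. These choices do not depend on $E$, so $u\in\mathcal G$. ∎

*Proof of Theorem 5.1.* Consider the $u\in\mathcal C$ whose subdifferentials have diameter less than $1/k$ throughout $\{|x|\le k\}$. They form an open set which contains the smooth functions. So the $C^1$ functions are residual, as in [K].

Intersect this set with the sets $\mathcal G$ of Lemma 5.2, for all positive integers $k$ and $\Lambda$, all balls $W$ with rational center and radius, and all $e$ in a countable dense set. Let $u$ belong to the resulting residual set, and let $E$ be a minimizer in $U\subset X_u$.

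The points which are $(e,k)$-flat in $U$ form an open subset of $\Sigma$. This subset is dense, because Lemma 5.2 applies to arbitrarily small balls $W$ containing any given point of $\Sigma$. Since $\Sigma$ is locally compact, the points which are $(e,k)$-flat for all our $e$ and $k$ form a dense residual set.

Let $x$ be such a point, fix $e$, and let $s_k$ be the corresponding radii. Rescale $E$ about $x$ by the factor $k^{1/6}/s_k$. In the ball of radius $k^{1/6}$, the result differs from a halfspace bounded by $e^\perp$ by volume less than $k^{-1/2}$. By the density estimates 2.3, the rescaled boundaries converge to $e^\perp$. The set of tangent planes at $x$ is closed, so it contains every plane.

A tangent plane to a Lipschitz graph cannot contain the graphing direction. The last assertion follows. ∎
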